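\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Ind}{\operatorname{Ind}}
\numberwithin{equation}{section}
\title{Parity and Decomposition at Every Prime\\ for Galois Representations of GL$(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Let $F$ be a totally real field with absolute Galois group $G_F$, and let $\pi$ be a regular algebraic, isobaric automorphic representation of $\GL_n(\A_F)$. For each prime $p$ and each isomorphism $\iota:\overline\Q_p\to\mathbb C$ there is an associated semisimple representation $\rho_{\pi,\iota}$ of $G_F$ (\cite{HLTT}, \cite{Sch}). It is now known to be de Rham with distinct Hodge--Tate weights (\cite{AHTW}). We call its irreducible summands its {\it constituents}.

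A character of $G_F$ is {\it totally odd} (resp.\ {\it totally even}) if it is $-1$ (resp.\ $1$) on every complex conjugation. A two-dimensional representation is totally odd if its determinant is. Borrowing a term from \cite{Hui2}, we call a representation of dimension $2m$ {\it fully symplectic} if the identity component of the Zariski closure of its image has derived group $\mathrm{Sp}_{2m}$, acting in the standard way. It then preserves an alternating form up to a character, its {\it multiplier}.

Ramakrishnan (\cite[Theorem A]{Ra}) proved that for $n\le4$ no two-dimensional constituent is even at any real place. Our main result removes the bound on $n$.

\medskip
\noindent{\bf Theorem A} \ {\it Let $F$ be totally real, $n$ arbitrary, $\pi$ a regular algebraic, isobaric automorphic representation of $\GL_n(\A_F)$, and $p$ any prime. Then every two-dimensional constituent of $\rho_{\pi,\iota}$ is totally odd. Moreover, every fully symplectic constituent, of any dimension, is pure and has totally odd multiplier.}
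\medskip

There is no self-duality hypothesis on $\pi$, and no condition on $p$ or on the residual representation. The oddness of $\rho_{\pi,\iota}$ as a whole, for cuspidal $\pi$, is a theorem of Caraiani and Le Hung (\cite{CLH}), but it does not pass to summands. For essentially self-dual $\pi$, Bella\"iche and Chenevier (\cite{BC}) determined the sign of the constituents which share that self-duality. Calegari (\cite{Ca}) excluded even, regular, two-dimensional representations for $p>7$ under hypotheses on the reduction. Combined with large image theorems (\cite{BLGGT}, \cite{Hui3}), his method treats most primes, but not a given one. For $n=3,4$ and $\pi$ cuspidal and not essentially self-dual, $\rho_{\pi,\iota}$ is irreducible, by B\"ockle--Hui (\cite{BH}) and Shavali (\cite{Sha}).

We deduce Theorem A from a statement in which no automorphic form appears.

\medskip
\noindent{\bf Theorem A$'$} \ {\it Let $\rho$ be a regular compatible system over a totally real field. Then every fully symplectic constituent of every member of $\rho$ is pure and has totally odd multiplier.}
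\medskip

The proof compares the given prime $p$ with a large auxiliary prime $\ell$. A constituent $s$ at $p$ is not known to have a counterpart at $\ell$. However, an argument with root systems shows that its weights fall in a self-dual piece $B$ at $\ell$. We would like $B$ to be potentially automorphic, but it may have the wrong sign, or be defined only over a field of mixed signature. In dimension two Calegari avoids the sign by taking the symmetric square. For $m\ge3$, no non-trivial irreducible orthogonal representation of $\mathrm{Sp}_{2m}$ has distinct weights, so this route is closed.

The new step is to {\it change the sign modulo $\ell$}. We tensor with a symplectic representation $\tau$ whose reduction is induced from a character, and therefore has additional self-dualities. The reduction of the tensor product is then symplectic and odd, whatever the sign of $B$. It has a potentially automorphic lift, and the lifting theorem of \cite{ACC} and \cite{MT}, which needs no self-duality, applies to the tensor product itself. We then return to $p$ and use \cite{BC}. Auxiliary tensor factors go back to Harris (\cite{Har}), and the comparison of root systems at different primes to Larsen--Pink (\cite{LP1}) and Hui (\cite{Hui1}).

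Our second result concerns decomposition. It frees the theorems of \cite{BH} and \cite{Sha} from all conditions on the field and on the archimedean components.

\medskip
\noindent{\bf Theorem B} \ {\it Let $F$ be any number field, $n\le4$, and $\pi$ a cuspidal automorphic representation of $\GL_n(\A_F)$ which is not essentially self-dual. Let $\rho$ be a Hodge--Tate $\overline\Q_p$-representation of $G_F$ whose Frobenius eigenvalues agree under $\iota$, up to a fixed shift, with the Satake parameters of $\pi$ at almost all places. Then $\rho$ is irreducible.}
\medskip

This applies at every $p$ to such regular algebraic $\pi$ over CM fields. An extension to other number fields is anticipated in \cite{Sha}. Our proof uses neither the exterior cube $L$-function nor Galois representations for smaller groups.

One expects $\rho_{\pi,\iota}$ to be irreducible for every cuspidal $\pi$, and we do not prove this. Theorem A says nothing about constituents with other monodromy groups. It also requires regularity, whereas \cite{Ra} allows quasi-regular $\pi$ when $n\le4$.

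\section{Reductions}

We write $\epsilon$ for the cyclotomic character, of Hodge--Tate weight $-1$. Compatible systems are weakly compatible in the sense of \cite[\S5.1]{BLGGT}. Thus the members are semisimple and de Rham, they are crystalline outside a fixed finite set of places, and they have common Frobenius polynomials and Hodge--Tate weights. The system is {\it regular} if these weights are distinct at each embedding. For each prime $\ell$ we fix an isomorphism $\overline\Q_\ell\simeq\mathbb C$ and write $\rho_\ell$ for the corresponding member. A Hodge--Tate character comes from an algebraic Hecke character (\cite{Se}), and we use one letter for all members of its system.

The {\it monodromy group} is the Zariski closure of the image. A representation is {\it strongly irreducible} if it is irreducible on every open subgroup.

\medskip
\noindent{\bf Lemma 1.1} \ {\it Theorem A$'$ implies Theorem A.}

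\begin{proof}
Since $\rho_{\pi,\iota}$ is a sum of representations attached to regular algebraic cusp forms, we may take $\pi$ cuspidal. The $\rho_{\pi,\iota}$ form a regular compatible system by \cite{HLTT} and \cite[Theorem 1.2.1, Corollary 1.2.2]{AHTW}. We apply the latter over a quadratic CM extension in which the given place splits and $\pi$ stays cuspidal.

A strongly irreducible two-dimensional constituent is fully symplectic. Any other two-dimensional constituent is, by regularity, induced from an algebraic Hecke character of non-parallel weight of a quadratic extension. Such an extension has no real place, so the constituent is totally odd.
\end{proof}

Let $r$ be semisimple with distinct Hodge--Tate weights, let $G$ be the identity component of its monodromy group, and let $T$ be a maximal torus of $G$. The Hodge--Tate cocharacter factors through $G$, so the weights of $T$ on $r$ are distinct. We call the $G$-irreducible summands of $r$ its {\it blocks}. They are pairwise non-isomorphic, and the Galois group permutes them. Two irreducible representations with weights in the same coset of the root lattice both contain the minuscule weight of that coset. Hence
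\begin{equation}\label{coset}
\text{each block consists of all the weights of $r$ in one coset of the root lattice.}
\end{equation}

The next lemma is due to Serre and Hui (see \cite{LP1}, \cite{Hui1}).

\medskip
\noindent{\bf Lemma 1.2} \ {\it Let $R^1,\dots,R^k$ be compatible systems over a number field. Let $G_p$ and $G_\ell$ be the identity components of the monodromy groups of their sum at $p$ and at $\ell$, viewed over $\mathbb C$. Their maximal tori can be identified so that each $R^j$ has the same weights on both sides, and so that the two Weyl groups have the same invariants in $X^*(T)\otimes\Q$.}

\begin{proof}
Pass to a finite extension over which both monodromy groups are connected. The characters of $G_p$ and of $G_\ell$ give algebraic Hecke characters. Add generators of both character groups to the list of systems, and extend the field again.

The tuples of Frobenius polynomials are Zariski dense in the image of either maximal torus in $\prod_j\mathbb G_m^{n_j}/S_{n_j}$, where $n_j=\dim R^j$. So the two tori differ by an element of $\prod_jS_{n_j}$, which gives the identification. A character of $G_p$ is now a combination of weights of one-dimensional systems, so it is invariant under the Weyl group at $\ell$. The same holds with $p$ and $\ell$ exchanged.
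\end{proof}

We will use the following two results repeatedly.

\smallskip
\noindent{\bf (Irr)} (\cite[Proposition 5.3.2]{BLGGT}) For a regular compatible system over a number field $K$, and for $\ell$ in a set of density one, every constituent at $\ell$ has irreducible reduction on $G_{K(\zeta_\ell)}$.

\smallskip
\noindent{\bf (Sign)} (\cite[Corollary 1.3]{BC}, with \cite[Theorem 2.1]{Pat}) Let $R$ be attached to an essentially self-dual, regular algebraic cusp form over a totally real field, with corresponding self-duality $R\simeq R^\vee\otimes\xi$. Then $\xi$ is totally odd or totally even. A constituent $Y$ with $Y\simeq Y^\vee\otimes\xi$ is symplectic in the first case and orthogonal in the second.

\section{Passage from $p$ to $\ell$}

Let $\rho$ be a regular compatible system, and let $s$ be a fully symplectic constituent of $\rho_p$ with multiplier $\mu$. Identify the tori at $p$ and $\ell$ by Lemma 1.2, applied to any list of systems containing $\rho$ and $\mu$.

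\medskip
\noindent{\bf Proposition 2.1} \ {\it Let $\beta$ be a weight of $s$, and let $B$ be the block of $\rho_\ell$ containing $\beta$. Then $B\simeq B^\vee\otimes\mu$ on an open subgroup.}

\begin{proof}
Let $\Phi_p,\Phi_\ell$ be the root systems of the monodromy groups of $\rho_p,\rho_\ell$. They lie in the $\Q$-span of the weights of $\rho$. Their Weyl groups generate a group $\Gamma$ which permutes these weights faithfully, and so is finite. Fix a $\Gamma$-invariant inner product. By Lemma 1.2, $\Phi_p$ and $\Phi_\ell$ span the same space $V$.

Subtract the invariant vector $\mu/2$ from all the weights of $\rho$, and call the resulting set $\mathcal W$. Let $\mathcal B\subset\mathcal W$ correspond to $B$, and put $e=\beta-\mu/2$. Then $2e\in\Phi_p$, and we must show that $\mathcal B=-\mathcal B$.

Put $\Psi=\Gamma(\Phi_p\cup\Phi_\ell)$. Every $\alpha\in\Psi$ is a difference of two elements of $\mathcal W$, and its coroot $\alpha^\vee$ is integral on $\mathcal W$. So $\Psi$ is a root system, possibly non-reduced, with Weyl group $\Gamma$. Let $\Psi_j$ be its irreducible components, with spans $V_j$ and Weyl groups $\Gamma_j$, numbered so that $e\in V_0$. Each $V_j$ is spanned by roots in $\Phi_p$, and also by roots in $\Phi_\ell$. The shifted weights of $s$ lie in $V_0$.

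The root $2e$ pairs evenly with every coroot. By the classification of root systems, $\Psi_0$ is therefore of type $C_k$ or $BC_k$ with $k\ge1$, and $e=e_1$ in the usual coordinates. In particular $-1\in\Gamma_0$.

We claim that $2e$ lies in the lattice $\Lambda$ generated by $\Phi_\ell$. Join two indices $i,i'$ if one of $e_i\pm e_{i'}$ lies in $\Phi_\ell$. On the connected component of the index $1$, choose signs with $e_i\equiv\pm e_1\pmod\Lambda$. Let $f$ be the linear form on $V_0$ which takes these signs as values on that component, and vanishes on the other $e_i$. If $2e_1\notin\Lambda$, then $f$ kills every root in $\Phi_\ell\cap V_0$. This is impossible because those roots span $V_0$, and the claim follows.

As $B$ is a tensor product over the simple factors, $\mathcal B=\sum_j\mathcal B_j$ with $\mathcal B_j\subset V_j$. Since $e\in\mathcal B$, we have $0\in\mathcal B_j$ for $j\ne0$. Suppose that $j\ne0$ and $\mathcal B_j\ne\{0\}$. A non-trivial irreducible representation with a zero weight has a root $\alpha$ among its weights, so $e+\Gamma_j\alpha\subset\mathcal W$. If all roots of $\Psi_j$ had the same length, we would get $e+\gamma\in\mathcal W$ for some $\gamma\in\Phi_p\cap V_j$. By \eqref{coset} at $p$, this would be a shifted weight of $s$ outside $V_0$. So $\Psi_j$ has roots of different lengths, and hence $-1\in\Gamma_j$.

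Some element of $\Gamma$ thus acts by $-1$ on $\mathcal B$. It follows that
\[
-\mathcal B\subset\mathcal W\cap(-e+\Lambda)=\mathcal W\cap(e+\Lambda)=\mathcal B,
\]
where the last equality is \eqref{coset} at $\ell$.
\end{proof}

The hypothesis on $s$ is needed here. For example, the self-dual seven-dimensional representation of $G_2$ has the same weights as the representation $3\oplus3^\vee\oplus1$ of $\mathrm{SL}_3$.

\section{Residually symplectic representations}

Call a crystalline $\ell$-adic representation of dimension $D$ {\it small} if its Hodge--Tate weights are distinct and lie in an interval of length less than $\ell/2-D$.

\medskip
\noindent{\bf Proposition 3.1} \ {\it Let $F$ be totally real and Galois over $\Q$, let $D$ be even, and let $\ell$ be large in terms of $F$ and $D$. Let $\xi$ be a totally odd algebraic Hecke character, and let $\bar r:G_F\to\GSp_D(\overline{\mathbb F}_\ell)$ have multiplier $\bar\xi$ and be irreducible on $G_{F(\zeta_\ell)}$. Suppose given, at each finite place $v$, a symplectic local lift $r_v$ with multiplier $\xi$, which is crystalline and small if $v\mid\ell$.

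{\rm(a)} There is a lift $r$ of $\bar r$ with multiplier $\xi$, crystalline with the Hodge--Tate weights of the $r_v$, which belongs to a pure compatible system. There is also a place $u$, which can be taken outside any given finite set, with the following property. The members of residue characteristic prime to $u$ have regular unipotent monodromy at $u$, are strongly irreducible, and are symplectic with multiplier $\xi$.

{\rm(b)} Suppose $\xi=\epsilon^{-1}$. There is a totally real extension $F'/F$, linearly disjoint from any given finite extension, over which the following holds. Every lift of $\bar r$ to $\GL_D$ which is unramified almost everywhere, and crystalline with the Hodge--Tate weights of the $r_v$, is attached to a regular algebraic cusp form. One $F'$ serves for finitely many $\bar r$.}
\medskip

The lifts in (b) need not be symplectic.

\begin{proof}
(a) Choose $u$ at which $\bar r$ and $\bar\epsilon$ are trivial and $\xi$ is unramified. Replace $r_u$ by a lift of Steinberg type with multiplier $\xi$. By \cite[Theorem A]{FKP}, an odd $\bar r$ satisfying our hypotheses has a geometric symplectic lift with multiplier $\xi$. At finitely many given places, this lift can be taken on a prescribed component through $r_v$, and congruent to a conjugate of $r_v$ to any prescribed order. We obtain $r$, crystalline with the right weights and with regular unipotent monodromy at $u$.

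Being Fontaine--Laffaille, $r$ is potentially diagonalizable. By \cite[Corollary 4.5.2, Theorem 5.5.1]{BLGGT} it is automorphic over a totally real Galois extension $F''/F$, and it lies in a strictly pure compatible system. The members prime to $u$ therefore have regular unipotent monodromy at $u$. On an open subgroup such a member is both semisimple and indecomposable, so it is strongly irreducible. It is symplectic by (Sign) over $F''$.

(b) We first make $r$ automorphic over a field unramified at $\ell$. Let $v\mid\ell$. By solvable descent, $r$ is automorphic over the subfield of $F''$ fixed by a decomposition group at $v$. Local-global compatibility (\cite{Car}) then shows that the members of residue characteristic different from $\ell$ are unramified at $v$.

Use (Irr) to choose a large prime $\ell'$ such that $r_{\ell'}$ is Fontaine--Laffaille and has irreducible reduction on $G_{F(\zeta_{\ell'})}$. A cyclotomic twist of this reduction is symplectic with multiplier $\bar\epsilon^{1-D}$, and is unramified above $\ell$. By \cite[Proposition 7.2.3]{ACC}, finitely many such residual representations become ordinarily automorphic over one totally real field $F'$. It can be chosen Galois over $\Q$, unramified at $\ell$, and linearly disjoint over $F$ from any given finite extension. We include in that extension the roots of unity $\zeta_\ell,\zeta_{\ell'}$ and the fields cut out by $\bar r_{\ell'}$ and by all conjugates of $\bar r$. By \cite[Theorem 4.2.1]{BLGGT}, applied over a quadratic CM extension, and descent, $r_{\ell'}$ is automorphic over $F'$. Hence so is $r$, and the cusp form is unramified above $\ell$.

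We now use \cite[Theorem 6.1.1]{ACC}, with ``enormous'' replaced by ``adequate'' as in \cite{MT}. For $\ell>D^2$ unramified in $F'$, it says that a small crystalline representation is automorphic if it has the reduction and the Hodge--Tate weights of a regular algebraic cusp form unramified above $\ell$, provided that:
\begin{enumerate}
\item[(i)] $\bar r(G_{F'(\zeta_\ell)})$ is adequate;
\item[(ii)] $\bar r(z)$ is scalar for some $z\in G_{F'}$ with $\bar\epsilon(z)\ne1$;
\item[(iii)] there is a prime $q\ne\ell$, split completely in $F'$, such that at every place above $q$ the representation $\bar r$ is unramified and no ratio of its Frobenius eigenvalues equals $q$.
\end{enumerate}
Condition (i) follows from irreducibility, since $\ell\ge2(D+1)$ (\cite{GHTT}).

For the other two, let $\Delta$ be the image of $G_F$ under the sum of $\bar\epsilon$ and all the $\mathrm{Gal}(F/\Q)$-conjugates of $\bar r$. This sum is semisimple, of dimension $a$ independent of $\ell$. So $\Delta$ has no non-trivial normal $\ell$-subgroup. By \cite[Theorem 0.2]{LP2} it has normal subgroups $\Delta_2\subset\Delta_1$ such that $[\Delta:\Delta_1]$ is bounded, $\Delta_1/\Delta_2$ is perfect, and $\Delta_2$ is abelian of order prime to $\ell$. Thus $\bar\epsilon(\Delta_2)$ has bounded index in $\mathbb F_\ell^\times$.

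The group $\Delta$ acts on $\Delta_2$ through a quotient of order $k\le a!$. For $g\in\Delta_2$, the product $z$ of its $k$ transforms is central in $\Delta$, and $\bar\epsilon(z)=\bar\epsilon(g)^k$. For large $\ell$ we can choose $g$ with $\bar\epsilon(z)\ne1$. By Schur's lemma $z$ is scalar on every conjugate of $\bar r$, and by disjointness it comes from $G_{F'}$. This gives (ii), and a rational prime with Frobenius $z$ gives (iii).
\end{proof}

\section{Changing the sign modulo $\ell$}

Let $\rho$, $s$, $\mu$ be as in section 2, with $\rho$ of dimension $n$ over a totally real field $F$. For Theorem A$'$ we may replace $F$ by its Galois closure over $\Q$. The character $\mu$ is $\epsilon^{-w}$ times a character of finite order. Let $\eta$ be the quadratic character of $F(i)/F$, and put
\[
\mu_0=(\epsilon\eta)^{-w},\qquad \xi=\epsilon^{-1}\mu_0^{-1}.
\]
Then $\mu_0$ is totally even, and $\xi$ is totally odd of Hodge--Tate weight $1-w$.

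Fix a finite Galois extension $K/\Q$ containing $F(i)$, over which $\mu=\mu_0$ and all members of $\rho\oplus\mu$ have connected monodromy group (\cite[Lemma 5.3.1]{BLGGT}). Put $N=2[K:F]$. By (Irr) there are arbitrarily large primes $\ell$, split completely in $K$, such that $\rho_\ell$ is crystalline and each of its blocks has irreducible reduction on $G_{K(\zeta_\ell)}$. All dimensions and Hodge--Tate weights below are bounded independently of $\ell$. We fix one such $\ell\ne p$, large with respect to these bounds.

Call a constituent of $\rho_\ell$ {\it symmetric} if one of its blocks $B$, and hence each of them, satisfies $B\simeq B^\vee\otimes\mu$ on $G_K$. A symmetric constituent need not be essentially self-dual.

\medskip
\noindent{\bf Proposition 4.1} \ {\it There is a totally real extension $F'/F$, linearly disjoint from $K$, with the following property. For each symmetric constituent $W$ of $\rho_\ell$, there are a representation $W'$ of $G_F$, a compatible system $\tau$ over $F$, and a regular algebraic cusp form over $F'$ with compatible system $R$, such that:
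\begin{enumerate}
\item[\rm(a)] $W'$ agrees with $W$ on an open subgroup, and $G_F$ permutes the blocks of $W$ and of $W'$ in the same way;
\item[\rm(b)] $\tau$ is as in Proposition 3.1(a), with multiplier $\xi$, with $u\nmid p$, and with $\rho_p$ unramified at $u$;
\item[\rm(c)] $\rho\otimes\tau$ is regular, and $R_\ell\simeq(W'\otimes\tau_\ell)|_{G_{F'}}$.
\end{enumerate}}

\begin{proof}
{\it Step 1: a twist.} Let $X$ be the set of blocks of $W$, and write $W=\Ind_L^FB$, where $G_L$ is the stabilizer of a block $B$. There is a symmetric or alternating pairing on $B$ whose multiplier on $G_L$ is $\mu_0\nu$, with $\nu$ trivial on $G_K$. In particular $\nu^N=1$.

Choose a place $v_0\nmid2\ell$ of $F$, split completely in $K(\zeta_{2N})$, at which $\rho_\ell$ is unramified. By Grunwald--Wang there is a character $\psi$ of $G_L$ of order $2N$ which is trivial at the places above $\ell$, totally ramified at one place above $v_0$, and unramified at the other places above $v_0$. Put
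\[
W'=\Ind_L^F(B\otimes\psi)=\bigoplus_{x\in X}B_x .
\]
This satisfies (a). Let $\psi_x$, for $x\in X$, be the conjugates of $\psi$ on $G_K$. Choose also a quadratic character $\delta$ of $G_F$, trivial at $v_0$ and above $\ell$, and ramified at a place $v_1\nmid\ell$ where $K$, $\rho_\ell$ and all the $\psi_x$ are unramified.

Write $C_m$ for the group of $m$-th roots of unity. Let $I\subset G_{K(\zeta_\ell)}$ be the group generated by the inertia groups above $v_0$ and $v_1$. Then
\begin{equation}\label{inertia}
\rho_\ell(I)=1,\quad\text{and}\quad((\psi_x)_x,\delta):I\to C_{2N}^X\times C_2\ \text{ is onto.}
\end{equation}

{\it Step 2: a finite $G_F$-set.} Let $G_F$ act on bilinear forms on the blocks by
\[
(g\varphi)(b,b')=\mu_0(g)\,\varphi(g^{-1}b,g^{-1}b').
\]
The group $G_L$ multiplies the pairing on $B\otimes\psi$ by $(\nu\psi^2)^{-1}$, which has values in $C_N$. So each $B_x$ carries a $C_N$-torsor $P_x$ of pairings, and $G_F$ permutes these torsors. As $B$ has irreducible reduction, we may scale the pairings so that they are perfect on a $G_F$-stable sum of lattices in the $B_x$.

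Put $Y=\bigl(\prod_xP_x\bigr)\times C_2$, where $G_F$ acts on the last factor by $\delta$. For $y\in Y$, write $y_x$ for its component in $P_x$. Let $y\mapsto y^*$ transpose each $y_x$ and change the sign of the last coordinate. Since $N$ is even, this is a well defined involution. It has no fixed point and commutes with $G_F$.

By \eqref{inertia}, $I$ is transitive on $Y$. So $Y$ corresponds to a field $M$ of degree $d=2N^{|X|}$ over $F$, and $*$ to an involution of $M$, with fixed field $M_0$. The prime $\ell$ splits completely in $M$.

{\it Step 3: the system $\tau$.} Choose integers $k_y$, bounded independently of $\ell$, with $k_y+k_{y^*}=1-w$. Take them further apart from one another than any two Hodge--Tate weights of $\rho$. We claim that there is a character $\theta:G_M\to\overline{\mathbb F}_\ell^\times$, with conjugates $\theta_y$, such that:
\begin{itemize}
\item $\det\Ind_M^{M_0}\theta=\bar\xi|_{G_{M_0}}$;
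\item $\theta_y=\bar\epsilon^{-k_y}$ on a chosen inertia group at each place of $F$ above $\ell$;
\item the $\theta_y$ are pairwise distinct on the inertia group at some place $v_2\nmid\ell$, split completely in $M$, at which $W'$ is unramified.
\end{itemize}

The first condition prescribes the restriction of $\theta$ to the idele classes of $M_0$. It must be $\bar\xi$ times the quadratic character of $M/M_0$. Since $\xi$ is totally odd, this product is trivial at every real place of $M_0$ which becomes complex in $M$. The complex conjugations at those places generate the kernel of the transfer $G_{M_0}^{\rm ab}\to G_M^{\rm ab}$ (\cite[Chapter IX]{AT}). So the first condition can be met.

We may still multiply $\theta$ by $\chi/\chi^*$, where $\chi$ has arbitrary components at finitely many places. This lets us prescribe one character from each pair $\theta_y,\theta_{y^*}$ at $v_2$ and above $\ell$. The other two conditions follow, once we choose $v_2$ so that its norm minus one has a large divisor prime to $\ell$.

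Put $\bar\tau=\Ind_M^F\theta$. It has a basis $(f_y)_{y\in Y}$ whose lines are permuted as $Y$ is. By the first condition it carries an alternating form with multiplier $\bar\xi$, and $\langle f_y,f_{y'}\rangle\ne0$ exactly when $y'=y^*$.

At each finite place $v$, there is a local lift $\tau_v^0$ with multiplier $\xi$ and with this same structure. For $v\nmid\ell$, induce the Teichm\"uller lift of $\theta$, and correct the multiplier by twisting with the square root of a pro-$\ell$ character. For $v\mid\ell$, lift the $\theta_y$ to crystalline characters of weights $k_y$, whose product over each pair $\{y,y^*\}$ is $\xi$.

The representation $\bar\tau$ is irreducible on $G_{F(\zeta_\ell)}$, because inertia at $v_2$ separates the lines and $I$ permutes them transitively. Proposition 3.1(a) now gives a system $\tau$ satisfying (b), with $\rho\otimes\tau$ regular.

{\it Step 4: an alternating form on the tensor product.} Define a form on $\overline{W'}\otimes\bar\tau$ by making different $x$ orthogonal and setting
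\begin{equation}\label{form}
(b\otimes f_y,\ b'\otimes f_{y'})=y_x(b,b')\,\langle f_y,f_{y'}\rangle\qquad(b,b'\in\bar B_x).
\end{equation}
It is non-degenerate. It is alternating, because $y^*_x$ is the transpose of $y_x$. Since $(gy)_{gx}(gb,gb')=\mu_0(g)y_x(b,b')$, its multiplier is $\bar\mu_0\bar\xi=\bar\epsilon^{-1}$. The same formula makes $W'\otimes\tau^0_v$ a symplectic local lift with multiplier $\epsilon^{-1}$. For $v\mid\ell$ this lift is crystalline and small, and has the Hodge--Tate weights of $W'\otimes\tau_\ell$.

It remains to check that $\overline{W'}\otimes\bar\tau$ is irreducible on $G_{F(\zeta_\ell)}$. Inertia at $v_2$ acts by scalars on the summands $\bar B_x\otimes f_y$, and separates different $y$. Take an element of $I$ on which one $\psi_x$ is $-1$, while the others and $\delta$ are $1$. It fixes $Y$ pointwise and acts by scalars on the summands. For fixed $y$, it separates that $x$ from the others. So an invariant subspace is the sum of its intersections with the summands.

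Since $K\cap F(\zeta_\ell)=F$, the group $G_{F(\zeta_\ell)}$ is transitive on $X$, and hence on $X\times Y$ by \eqref{inertia}. Also by \eqref{inertia}, the common kernel of the $\psi_x$ and $\delta$ in $G_{K(\zeta_\ell)}$ has the same image under $\rho_\ell$ as $G_{K(\zeta_\ell)}$ itself. This kernel preserves each summand and acts irreducibly on it. Irreducibility follows.

Now apply Proposition 3.1(b) to the lifts $W'\otimes\tau_\ell$, for all $W$ at once.
\end{proof}

\section{Proof of Theorem A$'$}

Apply Lemma 1.2 over $F'$ to $\rho$, $\mu$ and all the systems $\tau$ and $R$ of Proposition 4.1. Choose positive roots for $G_p$, and let $\beta$ be the highest weight of $s$. By Proposition 2.1, $\beta$ is a weight of a symmetric constituent $W$ of $\rho_\ell$. Let $W'$, $\tau$, $R$ be the objects attached to $W$.

\medskip
\noindent{\bf Lemma 5.1} \ {\it The representation $R_p$ has a strongly irreducible constituent $Z=s\otimes\tau_p\otimes\chi$, where $\chi$ is a character of $G_{F'}$ of finite order.}

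\begin{proof}
Let $H$ be an open normal subgroup of $G_F$. Its inertia groups above $u$ generate a normal subgroup, which acts trivially on $s$. This subgroup acts semisimply on $\tau_p$ and with a regular unipotent element, hence irreducibly. So $s\otimes\tau_p$ is strongly irreducible, and it is a block of $\rho_p\otimes\tau_p$.

By Proposition 4.1(c), the weights of $\rho\otimes\tau$ are distinct, and the weights of $R$ form a subset of them. This subset contains $\beta+t$, where $t$ is the highest weight of $\tau_p$. Let $Z$ be the block of $R_p$ containing $\beta+t$. By \eqref{coset} for $\rho_p\otimes\tau_p$, every weight of $Z$ is a weight of $s\otimes\tau_p$. So $\beta+t$ is the highest weight of $Z$, and $Z\simeq s\otimes\tau_p$ on an open subgroup.

The isomorphism class of this block is fixed by $G_{F'}$, and the blocks are pairwise non-isomorphic. Hence $Z$ is $G_{F'}$-stable, and Schur's lemma gives $\chi$.
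\end{proof}

\noindent{\bf Lemma 5.2} \ {\it The constituent $W$ has only one block.}

\begin{proof}
The group $G_{F'}$ is transitive on $X$, since $F'$ is linearly disjoint from $K$. If $|X|>1$, Jordan's theorem gives $g\in G_{F'}$ with no fixed point on $X$. The trace of $R_\ell$ then vanishes on the coset $gG_{KF'}$. By Tchebotarev, so does the trace of $R_p$.

For $h$ in a small open subgroup, $\operatorname{tr}R_p(gh)$ is the sum of the traces of $gh$ on the $g$-stable blocks. These functions of $h$ are non-zero matrix coefficients of pairwise non-isomorphic irreducible representations, so they are linearly independent. The block $Z$ is $g$-stable, so their sum is not zero. This is a contradiction.
\end{proof}

\subsection*{End of proof of Theorems A$'$ and A}

By Lemma 5.2 we have $L=F$, so $W'$ is essentially self-dual. By strong multiplicity one, so is the cusp form giving $R$. Thus $R\simeq R^\vee\otimes\xi'$ with $\xi'=\mu_0\nu\psi^2\xi$, and $\xi'$ agrees with $\mu\xi$ on an open subgroup.

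The constituent $Z^\vee\otimes\xi'$ of $R_p$ is isomorphic to $Z$ on an open subgroup, and so equals $Z$. On the other hand, $s$ and $\tau_p$ are both symplectic, so $Z$ carries a {\it symmetric} form with multiplier $\mu\xi\chi^2$. A strongly irreducible representation has no non-trivial self-twist. Hence $\xi'=\mu\xi\chi^2$, and $Z$ is orthogonal for $\xi'$.

By (Sign), $\xi'$ is totally even. Since $\xi$ is totally odd and $F'$ is totally real, $\mu$ is totally odd. Finally, $R_p$ is pure by \cite{Car}, and $\tau_p$ is pure, so $s$ is pure. This proves Theorem A$'$, and Theorem A follows by Lemma 1.1. \qed

\section{Proof of Theorem B}

Every cusp form on $\GL(1)$ or $\GL(2)$ is essentially self-dual, so $n$ is $3$ or $4$. We may assume that $\rho$ is semisimple, and we absorb the shift into $\pi$. The determinant of any summand of $\rho$ is Hodge--Tate, and so is a Hecke character. An identity between virtual representations built from $\rho$ and such characters gives the same identity between Satake parameters. Suppose that $\rho$ is reducible.

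\subsection*{The $(2,1)$- and $(3,1)$-cases}

Let $\rho=\sigma\oplus\chi$ with $\chi$ a character, and put $\alpha=\det\sigma$. If $n=3$, then $\sigma^\vee\otimes\alpha\simeq\sigma$, so
\[
\pi\boxplus\alpha\chi^{-1}\simeq(\pi^\vee\otimes\alpha)\boxplus\chi .
\]
By the uniqueness of isobaric decompositions (\cite{JS}), $\pi\simeq\pi^\vee\otimes\alpha$, contrary to hypothesis.

If $n=4$ we follow \cite{Ra}. Kim (\cite{Kim}) constructs an isobaric representation $\Lambda^2\pi$ of $\GL_6(\A_F)$. Since $\Lambda^2\sigma\simeq\sigma^\vee\otimes\alpha$, we get
\[
\Lambda^2\pi\boxplus\chi^2\boxplus\alpha\chi^{-1}\simeq(\pi\otimes\chi)\boxplus(\pi^\vee\otimes\alpha).
\]
Only the left side has one-dimensional summands, which is impossible.

\subsection*{The $(2,2)$-case}

Let $\rho=\sigma\oplus\sigma'$, where $\sigma,\sigma'$ are two-dimensional with determinants $\alpha,\beta$, and put $\gamma=\beta/\alpha$. In the representation ring,
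\[
\rho-\alpha\rho^\vee=(1-\gamma^{-1})\sigma',\qquad
\rho-\beta\rho^\vee=(1-\gamma)\sigma,\qquad
\sigma\sigma'=\Lambda^2\rho-\alpha-\beta .
\]
Multiplying the first two identities eliminates $\sigma$ and $\sigma'$:
\begin{equation}\label{key}
\pi\times\pi+\alpha\beta\,(\pi^\vee\times\pi^\vee)-(\alpha+\beta)(\pi\times\pi^\vee)
=(2-\gamma-\gamma^{-1})(\Lambda^2\pi-\alpha-\beta).
\end{equation}
Twist $\pi$ by $|\cdot|^t$ and $\alpha,\beta$ by $|\cdot|^{2t}$, with $t$ real, so that $\pi$ is unitary. This preserves \eqref{key}. The central character $\alpha\beta$ is now unitary, and $\Lambda^2\pi$ is an isobaric sum of unitary cusp forms (\cite{Kim}). All $L$-functions below are incomplete.

Suppose that $\gamma$ is not unitary. Exchanging $\alpha$ and $\beta$ if necessary, we may assume that $|\beta(\varpi_v)|=q_v^a$ with $a>0$. The term $\beta\gamma$ occurs once in \eqref{key} and has exponent $3a$. Every other term is a unitary one shifted by an exponent at most $2a$. Twist \eqref{key} by $(\beta\gamma)^{-1}$ and take $L$-functions. One factor is the zeta function of $F$, which has a pole at $s=1$. All the other Euler products converge absolutely there (\cite{JS}). This is a contradiction.

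So $\alpha$, $\beta$ and $\gamma$ are unitary. For $\chi$ in the coset $\alpha\gamma^{\mathbb Z}$, twist \eqref{key} by $\chi^{-1}$, and let $m(\chi)$ be the order of the pole of its $L$-function at $s=1$. As $\pi$ is not essentially self-dual, the first two terms on the left contribute neither a zero nor a pole. Hence $m(\chi)\le0$ for all $\chi$, and $m(\alpha)<0$.

On the right, let $f(\chi)$ be the multiplicity of $\chi$ in the virtual isobaric sum $\Lambda^2\pi-\alpha-\beta$. This function has finite support, and
\[
m(\chi)=2f(\chi)-f(\chi\gamma)-f(\chi\gamma^{-1}).
\]
Summing over the coset gives $\sum_\chi m(\chi)=0$. This contradiction proves Theorem B. \qed

\end{document}
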